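# Unitary cycles on odd orthogonal RZ-spaces and an Arithmetic Fundamental Lemma

Claude

*Autonomous unpublished manuscript*

**Contents.** 1 Introduction. *Part I: Orbital integrals.* 2 Pairs and lattice counts. 3 The Fundamental Lemma. *Part II: Intersection numbers.* 4 Unitary cycles on GSpin RZ-spaces. 5 The intersection of two unitary cycles. 6 The Arithmetic Fundamental Lemma.

## 1 Introduction

In [Co], Cornut builds an Euler system from the cycles that an embedding $U(n-1,1)\subset SO(2n-1,2)$ defines on an orthogonal Shimura variety. These cycles lie in arithmetic middle dimension, and for $n=1$ they are Heegner points. A basic local problem on the way to a Gross–Zagier formula for them is to express their intersection numbers at inert primes in analytic terms. For $n=1$, this is done by Gross's theory of canonical liftings [Gr]. For $n\ge2$, we know of no earlier formula, proved or conjectured.

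In this paper we solve the problem for all $n$, at hyperspecial level over $\mathbb Q_p$ with $p$ odd. The answer is an Arithmetic Fundamental Lemma (AFL): the intersection numbers are derivatives of orbital integrals on $GL_n\backslash SO(2n+1)/GL_n$. We also prove the corresponding Fundamental Lemma (FL) over every $p$-adic field with $p$ odd. We do not address smooth transfer or the global comparison.

The closest earlier result is the AFL for $U(n)\times U(n+1)$, conjectured in [Z1] and proved by W. Zhang [Z2] and Mihatsch–Zhang [MZ]. Other relatives are the linear AFL of Q. Li [Li] and the twisted AFL of Z. Zhang [ZZ].

We borrow several ideas from this circle. The enlargement of the problem to pairs of an operator and a vector appears in [M1] and [Liu]. Induction on the rank by means of the Weil representation of $SL_2$ is due to Zhang [Z2] and, in local form for the Jacquet–Rallis FL, to Beuzart-Plessis [BP]. Li and Zhang [LZ1] were the first to combine an uncertainty principle with local modularity on a Rapoport–Zink space (RZ-space).

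### Part I: Orbital integrals

Let $F$ be a $p$-adic field, $p\neq2$, with ring of integers $\mathcal O$, uniformizer $\pi$, valuation $v$ and residue cardinality $q$. Let $E/F$ be the unramified quadratic extension and put $\eta(a)=(-1)^{v(a)}$. Let $K$ be $E$ or $F\times F$. Fix $\delta\in\mathcal O_K^\times$ with $\bar\delta=-\delta$, taking $\delta=(1,-1)$ in the split case.

We view a hermitian $K$-space $(W,h)$ of rank $n$ as a quadratic $F$-space, with $Q(w)=(w,w)=h(w,w)$, and write $J$ for multiplication by $\delta$. Put $V=W\oplus Fe$ with $e\perp W$ and $Q(e)=1$, and consider
$$H=U(W)\subset G=SO(V).$$
There are three such pairs of groups. For $K=E$ we write $(G_0,H_0)$ if $W$ is *even*, meaning that it has a self-dual lattice, and $(G_1,H_1)$ if $W$ is *odd*. For $K=F\times F$ we write $(G',H')$, so that $H'=GL_n(F)$.

**Definition 1.1.** Put $\widetilde W=W\oplus Ke=V\oplus FJe$ and let $G$ fix $Je$. For $g\in G$, set
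$$x_g=J^{-1}gJg^{-1},\qquad a_k(g)=(x_g^ke,e).$$
We call $g$ *regular* if the matrix $(a_{i-j}(g))_{0\le i,j\le n}$ is invertible. Two regular elements *match* if they have the same $a_k$ for all $k$.

Matching is a bijection between the regular double cosets in $H'\backslash G'/H'$ and those in $H_0\backslash G_0/H_0\sqcup H_1\backslash G_1/H_1$, see Lemma 2.5. For $G_0$ and $G'$, fix a self-dual $\mathcal O_K$-lattice $\Lambda_0\subset W$. Let $G(\mathcal O)$ be the stabilizer of $\Lambda_0\oplus\mathcal Oe$ and give $H\cap G(\mathcal O)$ volume $1$. For regular $g\in G_0$ and $\gamma\in G'$, put
$$\mathrm{Orb}(g)=\int_{H_0\times H_0}1_{G_0(\mathcal O)}(h_1^{-1}gh_2)\,dh_1dh_2,$$
$$\mathrm{Orb}(\gamma,s)=\int_{H'\times H'}1_{G'(\mathcal O)}(h_1^{-1}\gamma h_2)\,\eta(\det h_1)|\det h_1|^s\,dh_1dh_2.$$
We write $\partial\mathrm{Orb}$ for the derivative at $s=0$. A transfer factor $\Omega(\gamma)=\pm1$ is defined in Section 2.2.

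**Theorem 1.2 (FL).** *Let $\gamma\in G'$ be regular. Then $\Omega(\gamma)\mathrm{Orb}(\gamma,0)$ equals $\mathrm{Orb}(g)$ if $\gamma$ matches $g\in G_0$. It vanishes if $\gamma$ matches an element of $G_1$.*

### Part II: Intersection numbers

Now let $F=\mathbb Q_p$ and let $W$ be odd. Then $V$ is the space of special quasi-endomorphisms of a basic GSpin RZ-space of hyperspecial level. Let $\mathcal M$ be a connected component of that space. It is regular of dimension $2n$.

The pair $(e,J|_W)$ defines a closed formal subscheme $\mathcal N\subset\mathcal M$ of dimension $n$. It is the image of the RZ-space of the unitary subgroup and is isomorphic to the unitary RZ-space of signature $(1,n-1)$, see Proposition 4.3. For $g\in G_1$, let $\mathcal N_g\subset\mathcal M$ be defined in the same way by the $g$-translate of $(e,J|_W)$. If the spinor norm of $g$ has even valuation, then $g$ acts on $\mathcal M$ and $\mathcal N_g=g\mathcal N$. For regular $g$, the intersection $\mathcal N\cap\mathcal N_g$ is a proper scheme, and we put
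$$\mathrm{Int}(g)=\chi\big(\mathcal M,\ \mathcal O_{\mathcal N}\otimes^{\mathbb L}\mathcal O_{\mathcal N_g}\big).$$

**Theorem 1.3 (AFL).** *Let $n\ge1$ and let $\gamma\in G'$ be a regular element that matches $g\in G_1$. Then*
$$\Omega(\gamma)\,\partial\mathrm{Orb}(\gamma)=-\mathrm{Int}(g)\log p.$$

Nothing is assumed about the dimension of $\mathcal N\cap\mathcal N_g$.

Both theorems are special cases of identities for pairs $(x,u)$ in which the vector $u$ has arbitrary length (Theorems 2.4 and 6.1). If $Q(u)$ is a unit, a reflection lowers the rank by one. For fixed $x$, we show that the difference of the two sides is, as a function of $u$, the Whittaker function of an $SL_2(\mathcal O)$-invariant vector. These two facts force it to vanish.

On the geometric side, $x$ defines a derived $1$-cycle with three kinds of components. Its projective curves are covered by [LZ1], and its horizontal curves are quasi-canonical liftings. It also contains formal curves in characteristic $p$ that leave the supersingular locus. We show that a maximal order acts along each of these. Mihatsch's comparison theorem [M1] then identifies the curve with the special fiber of a relative RZ-space of signature $(1,1)$ over a larger field. The multiplicities of the vertical components never have to be computed.

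# Part I. Orbital integrals

## 2 Pairs and lattice counts

### 2.1 Regular pairs

A *complex structure* on a quadratic space is a skew-adjoint operator with square $\delta^2$. It is the same as a hermitian structure inducing $Q$. For a hermitian $K$-space $W$ of rank $n\geq0$, put
$$S(W)=\{x\in \mathrm O(W)\mid JxJ^{-1}=x^{-1}\}.$$
The map $x\mapsto Jx$ is a bijection from $S(W)$ to the set of complex structures on $W$.

**Definition 2.1.** A pair $(x,u)\in S(W)\times W$ is *regular* if $V_0:=F[x]u$ spans $W$ over $K$. A *cyclic triple* $(V_0,x_0,u)$ consists of a non-degenerate quadratic space, an isometry, and a cyclic vector for that isometry.

**Lemma 2.2.** *The map $(W,x,u)\mapsto(V_0,x|_{V_0},u)$ is a bijection from isomorphism classes of regular pairs of rank $n$ over $K$ to isomorphism classes of cyclic triples of dimension $n$.*

*Proof.* The operators $Jx^k$ are skew-adjoint, so $(Jx^au,x^bu)=(Jx^{a+b}u,u)=0$. Thus $V_0\perp JV_0$, and for a regular pair $W=V_0\oplus JV_0=K\otimes V_0$. We have $x(a+Jb)=x_0a+Jx_0^{-1}b$ for $a,b\in V_0$. This formula defines the inverse map. ∎

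A regular pair over $E$ *matches* one over $F\times F$ if their triples are isomorphic. Equivalently, the numbers $(x^ku,u)$ agree.

The rule $\tau(x^ku)=x^{-k}u$ defines an isometric involution of $V_0$, and $x\tau$ is another one. Put $\varepsilon=\det x_0$ and
$$Y=\begin{cases}V_0^{\tau=\varepsilon}&n\text{ even},\\ V_0^{x\tau=-\varepsilon}&n\text{ odd},\end{cases}\qquad\qquad\omega(x,u)=\eta(\det Y).$$

**Definition 2.3.** For a regular pair, let $\mathcal L(x,u)$ be the set of self-dual $\mathcal O_K$-lattices $\Lambda$ with $x\Lambda=\Lambda$ and $u\in\Lambda$. Put $L=\bigoplus_{k=0}^{n-1}\mathcal Ox^ku$.

(1) If $K=E$, set $N(x,u)=|\mathcal L(x,u)|$. It is zero if $W$ is odd.

(2) If $K=F\times F$, let $\mathrm{pr}$ be the projection onto $U=W^{J=1}$ along $W^{J=-1}$, and identify $U(W)$ with $GL(U)$. Let $\ell(\Lambda)=[\mathrm{pr}\,\Lambda:\mathrm{pr}\,L]\in\mathbb Z$ be the relative index, normalized by $[M:gM]=v(\det g)$. Set
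$$\mathrm{Orb}(x,u,s)=\omega(x,u)\sum_{\Lambda\in\mathcal L(x,u)}(-q^{-s})^{\ell(\Lambda)}.$$

All these lattices lie between $\mathcal O_KL$ and its dual. Hence both counts are finite, and for fixed $V_0$ and $u$ they are locally constant in $x_0$.

**Theorem 2.4.** *If a regular pair $(x',u')$ over $F\times F$ matches $(x,u)$, then $\mathrm{Orb}(x',u',0)=N(x,u)$.*

### 2.2 Relation with the group version

An element $g\in G$ is regular if and only if the pair $(x_g,e)$ on $\widetilde W$ is regular. Put $\widetilde\Lambda_0=\Lambda_0\oplus\mathcal O_Ke$. For regular $\gamma\in G'$, define
$$\Omega(\gamma)=(-1)^{\ell_0}\,\omega(x_\gamma,e),\qquad \ell_0=\ell(\widetilde\Lambda_0).$$

**Lemma 2.5.** *(1) For fixed $K$ and varying $W$, the regular double cosets correspond bijectively to the cyclic triples of dimension $n+1$ with $Q(u)=1$ and $\det x_0=1$.*

*(2) We have $\mathrm{Orb}(g)=N(x_g,e)$ and $\Omega(\gamma)\mathrm{Orb}(\gamma,s)=q^{-s\ell_0}\mathrm{Orb}(x_\gamma,e,-s)$.*

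*Proof.* Let $J'$ be a complex structure on $\widetilde W$. By Witt's theorem, the complement of $\langle Je,J'Je\rangle$ is isometric to $W$. A hermitian space is determined by its quadratic space. So $J'=gJg^{-1}$ for some $g\in\mathrm O(V)$, unique up to right multiplication by $H$.

The Pfaffians of the alternating forms $(J'\cdot,\cdot)$ and $(J\cdot,\cdot)$ have ratio $\det g$. If $(x_g,e)$ is regular, then $V_0$ and $JV_0$ are Lagrangian for both forms, so the ratio is also $\det x_0$. Together with Lemma 2.2, this proves (1).

Self-dual hermitian lattices of equal rank are isomorphic. Hence the first argument also shows that $gJg^{-1}$ preserves $\widetilde\Lambda_0$ if and only if $g\in G(\mathcal O)H$. The integral over $h_2$ is therefore $1$ if $\Lambda=h_1\widetilde\Lambda_0$ is $x_g$-stable, and $0$ otherwise. These $\Lambda$ run through the self-dual lattices containing $e$. In the split case $v(\det h_1)=\ell_0-\ell(\Lambda)$. This proves (2). ∎

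In particular, Theorem 2.4 implies Theorem 1.2.

### 2.3 Splitting off a unit vector

Let $(x,u)$ be regular with $Q(u)\in\mathcal O^\times$. If $(xu,u)\notin\mathcal O$, then $\mathcal L(x,u)$ is empty. Otherwise we make the following construction, in which $r_w$ denotes the reflection in a vector $w$.

**Construction 2.6.** The integers $Q(xu+u)$ and $Q(xu-u)$ have sum $4Q(u)$. Choose $\lambda=\pm1$ such that $w=xu-\lambda u$ has unit length, and put $\tilde x=r_w\,x\,r_{Jw}$. Then
$$J\tilde x=r_{Jw}(Jx)r_{Jw},\qquad\qquad \tilde xu=\lambda u.\tag{2.1}$$
So $\tilde x\in S(W)$, and $\tilde x$ preserves $W^\flat=(Ku)^\perp$. Let $x^\flat$ be its restriction and let $u^\flat$ be the projection of $xu$ to $W^\flat$.

On $V_0$ we have $\tilde x=r_wx_0$. Thus the construction can be read off from the cyclic triple and preserves matching.

**Proposition 2.7.** *The pair $(x^\flat,u^\flat)$ is regular. We have $N(x,u)=N(x^\flat,u^\flat)$ if $K=E$, and $\mathrm{Orb}(x,u,s)=\mathrm{Orb}(x^\flat,u^\flat,s)$ if $K$ is split.*

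*Proof.* The map $x-\tilde x$ sends $V_0$ into $Fw\subset\langle u,u^\flat\rangle$. Hence the sequences $u,xu,\dots,x^{n-1}u$ and $u,u^\flat,\dots,(x^\flat)^{n-2}u^\flat$ differ by a unipotent triangular matrix. So $(x^\flat,u^\flat)$ is regular, and $[L:\mathcal Ou\oplus L^\flat]=0$.

A self-dual lattice containing $u$ has the form $\mathcal O_Ku\oplus\Lambda^\flat$. It contains $xu$ if and only if it contains $u^\flat$. In that case it is stable under $r_w$ and $r_{Jw}$, so it is $x$-stable if and only if it is $\tilde x$-stable. This gives a bijection $\mathcal L(x,u)\cong\mathcal L(x^\flat,u^\flat)$ that preserves $\ell$.

It remains to compare the signs $\omega$. The involution $x\tau$ interchanges $u$ and $xu$, so $w$ is one of its eigenvectors. Therefore $\rho=r_wx\tau$ is an involution of $V_0$. It equals $\lambda$ on $\langle u,xu\rangle$, and $\tilde x=\rho\tau$. On $V_0^\flat$, the involution $\lambda\rho$ fixes $u^\flat$ and inverts $x^\flat$. Hence on $V_0^\flat$ we have
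$$\tau^\flat=\lambda\rho,\qquad\qquad\tau^\flat x^\flat=\lambda\tau.$$
Note that $\tau^\flat x^\flat$ is conjugate to $x^\flat\tau^\flat$ by an isometry. Write $\sim$ for isometry up to orthogonal summands spanned by unit vectors. For each sign $\nu$ we get
$$V_0^{\tau=\nu}\sim(V_0^\flat)^{x^\flat\tau^\flat=\lambda\nu},\qquad\qquad V_0^{x\tau=\nu}\sim V_0^{\rho=\nu}\sim(V_0^\flat)^{\tau^\flat=\lambda\nu}.$$
Since $\varepsilon^\flat=-\lambda\varepsilon$, this gives $Y\sim Y^\flat$ for both parities of $n$. ∎

## 3 The Fundamental Lemma

### 3.1 Separable elements

Call $x$ *separable* if it belongs to a regular pair for which $x_0$ has separable characteristic polynomial. Such $x_0$ are dense in both components of $\mathrm O(V_0)$.

Fix a separable $x$. The fixed algebra of $x\mapsto x^{-1}$ in $F[x]$ has the form
$$A=\prod_{i\in I}F_i\times\prod_{j\in\Sigma}F_j.$$
Here $\Sigma\subset\{\pm1\}$ is the set of those signs that are eigenvalues of $x$, and $F_j=F$. The $F_i$ are fields over which $F[x]$ is quadratic étale. There are corresponding decompositions
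$$F[x,J]=\prod_{i\in I}B_i\times\prod_{j\in\Sigma}K,\qquad\qquad W=\bigoplus_{i\in I\cup\Sigma}W_i,$$
where $B_i$ is a quaternion algebra over $F_i$. The adjoint involution is the standard involution on each factor, and $W$ is free of rank one over $F[x,J]$.

Write $Q=\sum_i\mathrm{tr}_{F_i/F}Q_i$ with $F_i$-quadratic forms $Q_i$ on $W_i$. Each $Q_i$ is a multiple of a norm form. Put $\alpha(u)=(Q_i(u_i))_i\in A$. Then $(x,u)$ is regular if and only if $\alpha=\alpha(u)\in A^\times$. Its triple is then $F[x]$ with the form $\mathrm{tr}_{A/F}(\alpha f\bar f)$ and the vector $1$.

Every $\alpha\in A^\times$ defines a triple in this way. So we obtain functions $N(\alpha)$ and $\mathrm{Orb}(\alpha,s)$ on $A^\times$. Reduced norms are surjective. Hence the isomorphism class of $(W,x)$ is independent of $\alpha$ if $K$ is split, and depends only on the signs $\eta(\alpha_j)$, $j\in\Sigma$, if $K=E$.

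The centralizer $G_x$ of $x$ in $U(W)$ is the product of the norm one groups of the factors of $F[x,J]^{\rm op}$. It acts simply transitively on the vectors with a given invariant $\alpha\in A^\times$. We write $u_\alpha$ for such a vector and put $\mathrm{Nm}(\alpha)=\prod_{i\in I}N_{F_i/F}(\alpha_i)$.

**Lemma 3.1.** *The group $G_x$ has finitely many orbits on the $x$-stable $\mathcal O_K$-lattices $\Lambda$ with $\pi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$.*

*Proof.* By the Jordan–Zassenhaus theorem, the $\mathcal O[x,J]$-lattices form finitely many orbits under the unit group of the commutant of $F[x,J]$. For $g$ in this group, $g^*g\in A^\times$ and $(g\Lambda)^\vee=g(g^*g)^{-1}\Lambda^\vee$. If both $\Lambda$ and $g\Lambda$ satisfy the condition, then $g^*g$ lies in a fixed compact subset of $A^\times$. The homomorphism $g\mapsto g^*g$ is open with kernel $G_x$, and $\Lambda$ has open stabilizer. The claim follows. ∎

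### 3.2 Modular functions

Fix an additive character $\psi$ of $F$ with conductor $\mathcal O$. Put $\mathsf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\mathsf n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Consider the normalized principal series of $SL_2(A)$,
$$\Pi_s=\bigotimes_{i\in I}\mathrm{Ind}(|\cdot|_{F_i})\otimes\bigotimes_{j\in\Sigma}\mathrm{Ind}(\eta|\cdot|^s).$$
Restriction to $SL_2(\mathcal O_A)$ identifies all $\Pi_s$ with a single space $\Pi$. Let $f_s\in\Pi_s$ be the extension of $f\in\Pi$. With $k(b)=\max(0,-v(b))$, we have
$$f_s(\mathsf w\mathsf n(b))=f_0(\mathsf w\mathsf n(b))\prod_{j\in\Sigma}q^{-sk(b_j)}.\tag{3.1}$$
For $\alpha\in A^\times$, define
$$\mathcal W_s(f,\alpha)=|\mathrm{Nm}(\alpha)|^{-1}\int_Af_s(\mathsf w\mathsf n(b))\,\psi(-\mathrm{tr}_{A/F}\,\alpha b)\,db.$$
As usual, the integral is taken over a large compact open subgroup, where its value stabilizes.

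**Definition 3.2.** A function on $A^\times$ is *modular* if it equals $\mathcal W_0(f,\cdot)$ for some $f$ that is invariant under the diagonal subgroup $SL_2(\mathcal O)$.

**Lemma 3.3.** *(1) A modular function supported on $\{\mathrm{tr}\,\alpha\in\pi\mathcal O\}$ is zero.*

*(2) For $j\in\Sigma$, multiplication by $\eta(\alpha_j)$ preserves modularity.*

*Proof.* The function $b\mapsto f_0(\mathsf w\mathsf n(b))$ determines $f$ and tends to $0$ at infinity. Suppose that $A$ is a field and $\mathcal W_0(f,\cdot)=0$. Then the Fourier transform of this function is supported at $0$, so the function is constant and $f=0$. Taking tensor products, $\mathcal W_0$ is injective for every $A$.

In (1), injectivity shows that $f_0$ is fixed by $\mathsf n(\pi^{-1})$. This element and $SL_2(\mathcal O)$ generate $SL_2(F)$. So $f_0(\mathsf w\mathsf n(b))$ is invariant under translation by $F$, and hence is zero.

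For (2), $\mathrm{Ind}(\eta)$ is the direct sum of the spaces of Siegel–Weil sections of the two hermitian $E$-lines [KRa]. Their Whittaker functions are supported on $\eta=1$ and on $\eta=-1$, respectively. Thus multiplication by $\eta(\alpha_j)$ comes from an automorphism of $\Pi_0$. ∎

In the Weil representation of $SL_2(F)$ on $C_c^\infty(W)$, the element $\mathsf n(b)$ multiplies by $\psi(bQ)$. The element $\mathsf w$ acts by the Fourier transform, times $-1$ if $W$ is odd. We call $\phi$ *spherical* if it is fixed by $SL_2(\mathcal O)$. Equivalently, $\phi$ is fixed by $\mathsf w$ and supported on $\{Q\in\mathcal O\}$. The characteristic function of a self-dual lattice is spherical.

**Lemma 3.4.** *Let $\phi\in C_c^\infty(W)$ be spherical.*

*(1) Let $K=E$. The function $\alpha\mapsto\int_{G_x}\phi(gu_\alpha)\,dg$, extended by zero to the $\alpha$ not represented by $W$, is modular.*

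*(2) Let $K$ be split. For $j\in\Sigma$, choose coordinates $(c_j,c_j^*)$ on $W_j$ with $Q_j=c_jc_j^*$ and $c_j$ a coordinate on $\mathrm{pr}\,W_j$. Choose $u_\alpha$ with all $c_j=1$. Then*
$$\int_{G_x}\phi(gu_\alpha)\,\eta(\det g)|\det g|^s\,dg=\mathcal W_s(f^s,\alpha),$$
*where $f^s$ is holomorphic near $s=0$ with values in a finite-dimensional space of $SL_2(\mathcal O)$-invariant vectors.*

*Proof.* The Weil representation is the restriction of the tensor product of the Weil representations of $SL_2(F_i)$ attached to $(W_i,Q_i,\psi\circ\mathrm{tr})$. So it suffices to give, for each factor, an equivariant map to the principal series with the required Whittaker function, up to a non-zero constant.

If $i\in I$, or if $K=E$, take the Siegel–Weil section $f(g)=(g\phi)(0)$. Then $f(\mathsf w\mathsf n(b))$ is a constant times $\int\phi\cdot\psi(\mathrm{tr}\,bQ_i)$. Its Fourier transform is the density of the push-forward of $\phi$ along $Q_i$. This density is a constant times the orbital integral for a hermitian line, and a constant times $|\alpha_i|_{F_i}$ times the orbital integral for a quaternion algebra. In the split case, $\det$ is trivial on the quaternionic factors $SL_2(F_i)$ of $G_x$.

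For a split line, the partial Fourier transform $\tilde\phi(a,b)=\int\phi(a,c)\psi(bc)\,dc$ turns the Weil representation into right translation on $F^2$. Take the Godement section
$$f^s(g)=\int_{F^\times}\tilde\phi((0,t)g)\,\eta(t)|t|^{s+1}d^\times t,\qquad \mathrm{Re}(s)>-1.$$
By Fourier inversion, its Whittaker function at $\beta$ is $\int\phi(t,\beta/t)\eta(t)|t|^sd^\times t$, as required. ∎

**Corollary 3.5.** *The function $N(\alpha)$ is modular, and $\mathrm{Orb}(\alpha,s)=|\mathrm{Nm}(\alpha)|^s\,\mathcal W_s(f^s,\alpha)$ for a family $f^s$ as in Lemma 3.4.*

*Proof.* For $N$, sum Lemma 3.4(1) over the finitely many classes $(W,x)$ and over the finitely many $G_x$-orbits of $x$-stable self-dual lattices.

Let $K$ be split. For $i\in I$, the $F_i$-determinant of $(\mathrm{pr}\,u_i,\mathrm{pr}\,xu_i)$ is a non-zero $G_x$-invariant quadratic form in $u_i$. So it is a multiple of $Q_i$. With $u_\alpha$ chosen as in Lemma 3.4, we obtain
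$$\ell(\Lambda)=\ell_1(\Lambda)+v(\mathrm{Nm}\,\alpha),$$
where $\ell_1$ is independent of $\alpha$ and $\ell_1(g^{-1}\Lambda)=\ell_1(\Lambda)+v(\det g)$.

Next, $n\equiv|\Sigma|\bmod 2$ and $\varepsilon=\prod_{j\in\Sigma}j$. On $Fu_j$ we have $\tau=1$ and $x\tau=j$. For each of the four possible sets $\Sigma$, it follows that $Y$ has no component in any $W_j$. Hence $Y=\bigoplus_{i\in I}F_iy_iu_i$ with $y_i\in F[x]$ independent of $u$. Therefore $\omega=\pm\eta(\mathrm{Nm}\,\alpha)$ with a sign independent of $\alpha$.

The two factors $\eta(\mathrm{Nm}\,\alpha)$ cancel. Summing Lemma 3.4(2) over the orbits of lattices finishes the proof. ∎

*Proof of Theorem 2.4.* We use induction on $n$. For $n=0$, both sides are $1$. By local constancy we may assume that $x$ is separable. The function $\mathrm{Orb}(\alpha,0)-N(\alpha)$ is modular by Corollary 3.5. It vanishes if $\mathrm{tr}\,\alpha=Q(u)$ is not integral. By Section 2.3 and induction, it also vanishes if $Q(u)$ is a unit. So it is zero by Lemma 3.3. ∎

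### 3.3 The derivative

Put $\kappa(c)=\sum_{0\le m\le v(c)}q^m$ for $c\in F^\times$, and give $\mathcal O$ volume $1$. Let $\alpha[j,\beta]$ denote $\alpha$ with its $j$-th entry replaced by $\beta$.

**Proposition 3.6.** *There is a modular function $\Phi$ such that, for every $\alpha$ whose hermitian $E$-space is odd,*
$$\frac{\partial\mathrm{Orb}(\alpha)}{\log q}=\Phi(\alpha)+\sum_{j\in\Sigma}\int_FN(\alpha[j,\beta])\,\kappa(\alpha_j-\beta)\,d\beta.$$

*Proof.* By Theorem 2.4, $\mathcal W_0(f^0,\cdot)=N$, which vanishes at $\alpha$. So the factor $|\mathrm{Nm}(\alpha)|^s$ does not contribute to the derivative. Differentiating $f^s$ gives the modular term. It remains to differentiate each factor in (3.1).

Fix $j$ and all other entries of $\alpha$. Then $\varphi(\beta)=N(\alpha[j,\beta])$ is the Whittaker function of some $f\in\mathrm{Ind}(\eta)$. It is bounded with bounded support. As in the proof of Lemma 3.3, it follows that $f(\mathsf w\mathsf n(b))=\int\varphi(\beta)\psi(b\beta)\,d\beta$. On $\pi^{-R}\mathcal O$ we have $-k=\sum_{m=0}^{R-1}(1_{\pi^{-m}\mathcal O}-1)$. For large $R$, this gives
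$$-\int_{\pi^{-R}\mathcal O}k(b)f(\mathsf w\mathsf n(b))\psi(-\alpha_jb)\,db=\sum_{m=0}^{R-1}q^m\int_{\alpha_j+\pi^m\mathcal O}\varphi\ -\ R\,\varphi(\alpha_j).$$
Since $\varphi$ vanishes near $\alpha_j$, the right side is $\int\varphi(\beta)\kappa(\alpha_j-\beta)\,d\beta$. ∎

# Part II. Intersection numbers

From now on $F=\mathbb Q_p$ and $K=E$. Let $\breve F$ be the completed maximal unramified extension, with ring of integers $\breve{\mathcal O}$ and residue field $\mathbb F$. The letter $F'$ denotes a finite extension of $\breve F$.

## 4 Unitary cycles on GSpin RZ-spaces

### 4.1 Recollections

Let $\mathbb V$ be a quadratic space of dimension $m\ge2$, with determinant of even valuation and Hasse invariant $-1$. Odd hermitian spaces have this property. Let $\mathsf L$ be a self-dual lattice of the same rank and determinant. We write $\mathcal M=\mathcal M(\mathbb V)$ for any connected component of the basic RZ-space of $\mathrm{GSpin}(\mathsf L)$, acting on the Clifford algebra $C(\mathsf L)$.

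We use the following standard facts, see [HP], [Kim] and [LZ2, §§4–5].

**(G1)** The space $\mathcal M$ is formally smooth of relative dimension $m-2$ over $\breve{\mathcal O}$. The algebra $C(\mathbb V)$ acts on the framing object by quasi-endomorphisms. The locus $\mathcal Z(\xi)$ where $\xi\in C(\mathbb V)$ lifts to an endomorphism is closed, and we use the same notation for sets of elements. For $0\ne u\in\mathbb V$, it is a Cartier divisor, which is empty if $Q(u)\notin\mathcal O$. An element $\xi\in\mathrm{GSpin}(\mathbb V)$ of unit spinor norm acts on $\mathcal M$ with fixed locus $\mathcal Z(\xi)$. Every quasi-compact closed subscheme is fixed by an open subgroup.

**(G2)** Let $\sigma$ be the Frobenius on $\mathbb V\otimes\breve F$. A self-dual $\breve{\mathcal O}$-lattice $L$ is *special* if $(L+\sigma L)/L$ has length $1$. Special lattices fall into two classes, where $L$ and $L'$ are in the same class if $(L+L')/L$ has even length. The set $\mathcal M(\mathbb F)$ is one of these classes. The tangent space of $\mathcal M_{\mathbb F}$ at a point with Hodge line $\mathrm{Fil}$ is $\mathrm{Hom}(\mathrm{Fil},\mathrm{Fil}^\perp/\mathrm{Fil})$. On the generic fiber, the Hodge line defines an étale map to the quadric of isotropic lines.

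**(G3)** If $Q(u)$ is a unit and $m\geq3$, then $\mathcal Z(u)=\mathcal M(u^\perp)$, compatibly with $\mathcal Z(\xi)$ for $\xi\in C(u^\perp)$.

**(G4)** The representation $\mathsf L$ gives an $F$-crystal on $\mathcal M$. At $y\in\mathcal M(\mathcal O_{F'})$, it gives a self-dual lattice $T_y$ in the crystalline representation attached to $(\mathbb V\otimes\breve F,\mathrm{Fil}_y)$. By Tate's theorem, $y\in\mathcal Z(u)$ if and only if $u\perp\mathrm{Fil}_y$ and the resulting vector lies in $T_y$. Likewise, $\xi\in\mathrm{GSpin}(\mathbb V)$ of unit spinor norm fixes $y$ if and only if it preserves $\mathrm{Fil}_y$ and $T_y$.

Let $\mathcal U_n$ be the unitary RZ-space of signature $(1,n-1)$ and height $0$. It is connected and formally smooth of relative dimension $n-1$ [VW]. Let $\mathcal X$ be its universal group and let $\mathcal Y$ be the canonical lifting of signature $(0,1)$. The space of special homomorphisms is odd of rank $n$. We write $\mathcal Z^{\rm KR}(u)$ for the Kudla–Rapoport divisors.

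**(U1)** ([KR], [LZ1, §2].) For $n\ge2$ and $u\neq0$, the divisor $\mathcal Z^{\rm KR}(u)$ is flat over $\breve{\mathcal O}$ with smooth generic fiber. For a lattice $L$ of full rank, $\mathcal Z^{\rm KR}(L)$ is a proper scheme. The vectors that lift at a given $\mathbb F$-point form a *vertex lattice* $\Lambda$, meaning $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. If $M_0$ is self-dual of rank $d$, then $\mathcal Z^{\rm KR}(M_0)\cong\mathcal U_{n-d}$. The restriction of $\mathcal Z^{\rm KR}(u)$ to it is empty unless the projection of $u$ to $M_0[1/p]$ lies in $M_0$. In that case it is the divisor of the projection of $u$ to $M_0^\perp$.

**(U2)** ([KR, Theorem 1.1, §8], [LZ1, §4.1].) We have $\mathcal U_2\cong\mathrm{Spf}\,\breve{\mathcal O}[[t]]$. If $r=v(Q(w))\ge0$, then $\mathcal Z^{\rm KR}(w)-\mathcal Z^{\rm KR}(w/\pi)$ is a quasi-canonical divisor. It is the formal spectrum of a discrete valuation ring of degree $d_r$ over $\breve{\mathcal O}$, where $d_0=1$ and $d_r=q^r+q^{r-1}$ for $r\geq1$. These statements also hold for the relative space $\mathcal U_{2,F_1}$ over a finite extension $F_1/F$. Let $w,u$ be a basis, let $a$ be the minimal valuation of an entry of its Gram matrix, and let $b$ be the valuation of the determinant. Then
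$$\mathcal Z^{\rm KR}(w)\cdot\mathcal Z^{\rm KR}(u)=\tfrac12\sum_{0\le l\le a}p^l(b+1-2l).\tag{4.1}$$

**(U3)** (Local modularity, [LZ1, §§5.3, 6.2, 6.3].) For a projective curve $C\subset\mathcal U_{n,\rm red}$, the function $u\mapsto\deg\mathcal O(\mathcal Z^{\rm KR}(u))|_C$ extends to a Schwartz function $\phi$ with $\hat\phi=-\phi$. In particular, $\phi$ is spherical.

**(U4)** ([M1, Theorems 3.1 and 4.5, Lemma 4.9, Proposition 4.14, §9].) Write the space of special homomorphisms as an orthogonal sum $\mathbb V_1\oplus\mathbb V'$. Assume that $\mathbb V_1$ is hermitian of rank $2$ over a field $E_1=E\otimes F_1$, with $Q|_{\mathbb V_1}=\mathrm{tr}_{F_1/F}Q_1$. Consider the locus in $\mathcal U_n$ where $\mathcal O_{E_1}\times\mathcal O_E$ acts, with signature $(0,*)$ on the second factor. It is a disjoint union of copies of $\mathcal U_{2,F_1}$, finitely many for each self-dual lattice $\Lambda'\subset\mathbb V'$. On such a copy, $\mathcal Z^{\rm KR}(u_1+u')$ is empty if $u'\notin\Lambda'$. Otherwise it is the Kudla–Rapoport divisor of a vector of length $Q_1(u_1)/\vartheta_1$, where $\vartheta_1$ generates the inverse different of $F_1/F$.

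### 4.2 The cycles $\mathcal N_J$

Let $\dim\mathbb V=2n$ and let $J$ be a complex structure on $\mathbb V$. Let $\zeta\in E^\times$ have order $p+1$. It has norm $1$, and $\mathcal O_E=\mathcal O[\zeta]$. Through $J$, it defines an element $\zeta_J\in SO(\mathbb V)$.

Choose an orthogonal hermitian basis $e_1,\dots,e_n$. The subalgebra $F[e_i\cdot Je_i]\subset C(\mathbb V)$ is isomorphic to $E$ and contains a root of unity that acts on $Ee_i$ as $\zeta$. The product of these roots of unity is a lift $\tilde\zeta_J\in\mathrm{GSpin}(\mathbb V)$ of order prime to $p$. Up to $\mathcal O^\times$, it is the only lift of unit spinor norm.

**Definition 4.1.** We put $\mathcal N_J=\mathcal Z(\tilde\zeta_J)\subset\mathcal M(\mathbb V)$. In the notation of the introduction, $\mathcal N_g$ is the cycle $\mathcal N_{gJg^{-1}}\subset\mathcal M(gW)=\mathcal Z(ge)\subset\mathcal M(V)$, and $\mathcal N$ is the case $g=1$.

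**Lemma 4.2.** *(1) On $\mathcal N_J$, the set of vectors that lift is stable under $J$.*

*(2) If $n\ge2$ and $Q(u)$ is a unit, then $\mathcal N_J\cap\mathcal Z(u)=\mathcal N_{J^\flat}\subset\mathcal M(\mathbb V^\flat)$, where $J^\flat$ is the restriction of $J$ to $\mathbb V^\flat=\langle u,Ju\rangle^\perp$.*

*Proof.* Part (1) follows from $\tilde\zeta_Ju\tilde\zeta_J^{-1}=\zeta_Ju$. For (2), take $e_1=u$. The first factor of $\tilde\zeta_J$ lies in $\mathcal O[u\cdot Ju]^\times$, so it is an automorphism over $\mathcal Z(u,Ju)$. Now apply (G3) twice. ∎

**Proposition 4.3.** *The cycle $\mathcal N_J$ is the part of the RZ-space of the centralizer of $J$ that lies in $\mathcal M$. There is an isomorphism $\mathcal N_J\cong\mathcal U_n$ that identifies $\mathbb V$, the $F$-crystal and the lattices $T_y$ with the corresponding realizations of $\mathrm{Hom}_{\mathcal O_E}(\mathcal Y,\mathcal X)$. It identifies $\mathcal N_J\cap\mathcal Z(u)$ with $\mathcal Z^{\rm KR}(u)$.*

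*Proof. First step: the fixed locus.* The fixed locus of an automorphism of order prime to $p$ is formally smooth. Since $\zeta\not\equiv\zeta^{-1}\bmod p$, (G2) shows that its relative dimension is $n-1$.

A $J$-stable self-dual lattice is a sum $L_+\oplus L_-$ of mutually dual eigenlattices. It is special if and only if one of $L_+$ and $\sigma L_-$ contains the other with colength $1$. Both signs $[L_+:\sigma L_-]=\pm1$ occur, as one sees by splitting off an odd line from $\mathbb V$. For two such lattices,
$$2[L_+:L'_+]=[L_+:\sigma L_-]-[L'_+:\sigma L'_-],$$
and $[L_+:L'_+]$ has the parity of the length of $(L+L')/L$. Hence $\mathcal N_J(\mathbb F)$ consists of all $J$-stable special lattices of one sign.

Take one of them as base point. We may trivialize it so that $J$ is defined on $\mathsf L$, because $\mathsf L$ has complex structures of both orientations. Then the Frobenius element lies in the centralizer $\widetilde H\subset\mathrm{GSpin}(\mathsf L)$ of $J$.

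By Kim's theorem [Kim], RZ-spaces of Hodge type are formally smooth, have the affine Deligne–Lusztig sets as their $\mathbb F$-points, and agree with the usual spaces in the PEL case. They are functorial and compatible with products, and closed immersions of groups induce closed immersions. Thus $\mathrm{RZ}_{\widetilde H}\cap\mathcal M$ is formally smooth of relative dimension $n-1$, and its $\mathbb F$-points are the lattices just described. It is fixed by the central element $\tilde\zeta_J\in\widetilde H(\mathcal O)$. So it equals $\mathcal N_J$.

*Second step: the spin module.* Let $u\in\mathsf L$ act on $\mathsf S=\bigwedge_{\mathcal O_E}\mathsf L$ as the sum of $u\wedge(\cdot)$ and contraction with $h(\cdot,u)$. This makes $\mathsf S$ a module over the matrix algebra $C(\mathsf L)$, so $C(\mathsf L)\cong\mathsf S^{2^{n-1}}$. The group $\widetilde H$ preserves the grading of $\mathsf S$. It acts on $\bigwedge^0$ by a character whose norm is the spinor norm, and
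$$\mathsf L\cong\mathrm{Hom}_{\mathcal O_E}\big(\textstyle\bigwedge^0,\bigwedge^1\big)\tag{4.2}$$
as representations of $\widetilde H$.

The map $\widetilde H\to GU(\bigwedge^0)\times GU(\bigwedge^1)$ is a closed immersion. Up to conjugating the $\mathcal O_E$-action, the two factors have signatures $(0,1)$ and $(1,n-1)$. Functoriality gives a closed immersion $\mathcal N_J\to\mathcal U_n$. It is an isomorphism, because both sides are formally smooth of the same dimension and $\mathcal U_n$ is connected. The statement about realizations follows from (4.2).

*Third step: divisors.* Over $\mathcal N_J$, the groups $\mathcal Y$ and $\mathcal X$ are direct factors of the universal group. The special homomorphism attached to $u$ is a matrix entry of the special endomorphism $u$. Hence $\mathcal N_J\cap\mathcal Z(u)\subset\mathcal Z^{\rm KR}(u)$.

For $n=1$, the only other entry is its adjoint, so equality holds. For $n\ge2$, (U1) allows us to test the reverse inclusion on $\mathcal O_{F'}$-points. There, both conditions say that $u\in T_y$. ∎

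### 4.3 Intersection numbers of pairs

Let $\mathbb V$ be an odd hermitian space. For a regular pair $(x,u)$ on $\mathbb V$, put
$$\mathrm{Int}(x,u)=\chi\big(\mathcal M,\ \mathcal O_{\mathcal N_J}\otimes^{\mathbb L}\mathcal O_{\mathcal N_{Jx}}\otimes^{\mathbb L}\mathcal O_{\mathcal Z(u)}\big).$$
By Lemma 4.2(1), all $x^ku$ lift on the triple intersection. So this intersection lies in the proper scheme $\mathcal N_J\cap\mathcal Z(L)$, with $L$ as in Definition 2.3, and $\mathrm{Int}(x,u)$ is finite. It vanishes unless $Q(u)$ and $(xu,u)$ are integral.

We will use specialization to the normal cone. Let $\mathcal I$ be the ideal of $\mathcal N_{Jx}$ and let $\mathcal D\subset\mathcal M$ be a closed formal subscheme. Let $0^*$ denote derived restriction to the zero section of the normal bundle of $\mathcal N_{Jx}$. Over any quasi-compact open set, we have
$$[\mathcal O_{\mathcal D}\otimes^{\mathbb L}\mathcal O_{\mathcal N_{Jx}}]=0^*[\mathrm{gr}_{\mathcal I}\mathcal O_{\mathcal D}]\tag{4.3}$$
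in the Grothendieck group of coherent sheaves on $\mathcal D\cap\mathcal N_{Jx}$. This follows from the Tor spectral sequence of the $\mathcal I$-adic filtration, which converges by the Artin–Rees lemma.

**Proposition 4.4.** *(1) For regular $g\in G_1$, we have $\mathrm{Int}(g)=\mathrm{Int}(x_g,e)$.*

*(2) In the situation of Construction 2.6 with $n\ge2$, we have $\mathrm{Int}(x,u)=\mathrm{Int}(x^\flat,u^\flat)$.*

*(3) The number $\mathrm{Int}(x,u)$ is locally constant in $x$.*

*Proof.* (1) Inside $\mathcal M(\widetilde W)$, the divisor $\mathcal Z(Je)=\mathcal M(V)$ meets $\mathcal N_J$ and $\mathcal N_{gJg^{-1}}$ properly, in $\mathcal N$ and $\mathcal N_g$. The projection formula gives $\mathrm{Int}(g)=\mathrm{Int}(x_g,Je)$. On $\mathcal N_J$, the divisors of $e$ and $Je$ agree.

(2) Put $\mathcal M^\flat=\mathcal Z(u,Ju)$. We claim that
$$\mathcal N_{Jx}\cap\mathcal M^\flat=\mathcal N_{J\tilde x}\cap\mathcal Z(u)\cap\mathcal Z(Ju^\flat)=\mathcal N_{J^\flat x^\flat}\cap\mathcal Z(Ju^\flat).$$
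By Lemma 4.2(1), the vectors $u$, $Ju$, $Jxu$, $Ju^\flat$ and $Jw$ all lift on both of the first two loci. Over $\mathcal Z(Jw)$, the element $Jw$ is an automorphism. By (2.1), it conjugates $\tilde\zeta_{Jx}$ to $\tilde\zeta_{J\tilde x}$, up to a unit. This proves the first equality. The second is Lemma 4.2(2).

The right side is a Cartier divisor on $\mathcal N_{J^\flat x^\flat}$ by Proposition 4.3. The left side is a Cartier divisor on $\mathcal N_{Jx}\cap\mathcal Z(u)$ by (U1), because $Ju\notin\langle u,Jxu\rangle$. So neither intersection has higher Tor-terms. The projection formula gives
$$\mathrm{Int}(x,u)=\chi\big(\mathcal M^\flat,\ \mathcal O_{\mathcal N_{J^\flat}}\otimes^{\mathbb L}\mathcal O_{\mathcal N_{Jx}\cap\mathcal M^\flat}\big)=\mathrm{Int}(x^\flat,Ju^\flat)=\mathrm{Int}(x^\flat,u^\flat).$$

(3) This is a statement of the kind proved in [M2], and we give a direct argument. If $x'$ is close to $x$, then $L$ is unchanged and $Jx'=g(Jx)g^{-1}$ with $g$ close to $1$. By (G1), we may assume that $g$ acts trivially on the first infinitesimal neighborhood of $\mathcal N_J\cap\mathcal Z(L)$.

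Then the triple intersections for $x$ and $x'$ coincide. Let $\mathfrak a$ be their ideal and put $\mathcal D=\mathcal N_J\cap\mathcal Z(u)$. By (4.3), $\mathrm{Int}(x,u)$ is determined by $\mathrm{gr}_{\mathfrak a}\mathcal O_{\mathcal D}$ and the map $\mathcal I/\mathfrak a\mathcal I\to\mathfrak a/\mathfrak a^2$. The element $g$ identifies these maps for $x$ and $x'$. ∎

## 5 The intersection of two unitary cycles

In this section $n\ge2$ and $x\in S(\mathbb V)$ is separable. We use the notation of Section 3.1 and put $Z=\mathcal N_J\cap\mathcal N_{Jx}$. The group $G_x$ acts on $\mathcal M$ and preserves both cycles.

A *formal curve* in $Z$ is a closed formal subscheme $C=\mathrm{Spf}\,R$, with $R$ a one-dimensional complete local domain, that is not contained in $\mathcal M_{\rm red}$. It is *vertical* if $pR=0$ and *horizontal* otherwise. If $(x,u)$ is regular, then $Z\cap\mathcal Z(u)$ is a scheme. So $C\cap\mathcal Z(u)$ has finite length, which we denote by $C\cdot\mathcal Z(u)$.

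### 5.1 Horizontal curves

For $j\in\Sigma$, let $P_j$ be the hermitian line of parity opposite to that of $\mathbb V_j$. The space $W^{(j)}=\mathbb V_j^\perp\oplus P_j$ is even. We let $x$ act on it, by the sign $j$ on $P_j$.

Let $M\subset\mathbb V_j^\perp$ be an integral $\mathcal O_E$-lattice with $M^\vee/M$ cyclic. Write $M=M_0\oplus\mathcal O_Ew$ orthogonally, with $M_0$ self-dual, and put $r=v(Q(w))$. Let $C_M$ be the quasi-canonical divisor of $w$ in $\mathcal Z^{\rm KR}(M_0)\cong\mathcal U_2$.

Let $\mathcal L_M$ be the set of self-dual lattices $\Lambda\subset W^{(j)}$ with $\Lambda\cap\mathbb V_j^\perp=M$. Choose $w'\in P_j$ with $Q(w')=-Q(w)$. Then $\mathcal L_M$ consists of the $d_r$ lattices
$$M+\mathcal O_Ew'+\mathcal O_E\,p^{-r}(w+\theta w'),\tag{5.1}$$
where $\theta$ runs through the elements of norm $1$ in $\mathcal O_E/p^r$. They form one orbit under $U(P_j)$.

**Lemma 5.1.** *The horizontal curves in $Z$ are the $C_M$ for which the lattices in $\mathcal L_M$ are $x$-stable, and distinct $(j,M)$ give distinct curves. At their generic points, $\mathcal N_J$ and $\mathcal N_{Jx}$ meet transversally.*

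*Proof.* Let $y\in Z(\mathcal O_{F'})$. The line $\mathrm{Fil}_y$ is an eigenline of both $J$ and $Jx$. So $x$ acts on it by a sign $j\in\Sigma$.

Now consider any $y\in\mathcal N_J(\mathcal O_{F'})$ with $\mathrm{Fil}_y\subset\mathbb V_j\otimes F'$. The filtration is trivial on $\mathbb V_j^\perp$. Hence $T_y[1/p]$ is the orthogonal sum of $\mathbb V_j^\perp$ and a hermitian line on which $x=j$. Since $T_y$ is self-dual, this line is $P_j$. Put $M=T_y\cap\mathbb V_j^\perp$. It is saturated of corank one in $T_y$, so $M^\vee/M$ is cyclic and $T_y\in\mathcal L_M$.

By (G4), $M$ is the set of vectors in $\mathbb V_j^\perp$ that lift at $y$. Thus the points with a given $M$ are exactly those of $C_M$. Again by (G4), such a point lies on $\mathcal N_{Jx}$ if and only if $T_y$ is $x$-stable.

Near $y\in Z$, the period map identifies the two cycles with the projective spaces of the eigenspaces of $J$ and $Jx$ that contain $\mathrm{Fil}_y$. On the intersection of these eigenspaces we have $x=j$, so the intersection is $\mathrm{Fil}_y$. This proves transversality. ∎

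**Proposition 5.2.** *For regular $(x,u)$ and $\alpha=\alpha(u)$,*
$$\sum_{C\text{ horizontal}}C\cdot\mathcal Z(u)=\sum_{j\in\Sigma}\int_FN(\alpha[j,\beta])\,\kappa(\alpha_j-\beta)\,d\beta.$$

*Proof.* Fix $j$ and $M$, and write $u=u'+u_j$ with $u'\in\mathbb V_j^\perp$. Let $N_M(\beta)$ be the number of lattices in $\mathcal L_M$ that contain $u'+z$, where $z\in P_j$ has length $\beta$. Put $N_M(\beta)=0$ if there is no such $z$. By Lemma 5.1, it suffices to show
$$C_M\cdot\mathcal Z(u)=\int_FN_M(\beta)\,\kappa(\alpha_j-\beta)\,d\beta.\tag{5.2}$$

Both sides vanish unless the projection of $u$ to $M_0[1/p]$ lies in $M_0$. So we may assume $M_0=0$ and $u'=cw$. Put $k=-v(c)$ and $l=v(\alpha_j)$. The sum $r+l$ is odd, so $m:=v(Q(u))=\min(r-2k,l)$. From (5.1) we read off
$$N_M(\beta)=\begin{cases}d_r\cdot1[v(\beta)\ge r,\ v(\beta)\equiv r\bmod2]&k\le0,\\ p^{r-k}\cdot1[\beta+Q(u')\in p^{r-k}\mathcal O]&1\le k\le r,\\0&k>r.\end{cases}$$
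The left side of (5.2) is the difference of the values of (4.1) for $(w,u)$ and $(w/p,u)$. Their invariants $b$ are $r+l$ and $r+l-2$.

*Case 1: $k\le0$ and $l>r$.* The invariants $a$ are $r$ and $r-2$. So the left side is
$$d_r\,\frac{l-r+1}2+\frac{p^r-1}{p-1}.$$
For $0\le i<l$, the integral of $\kappa(\alpha_j-\beta)$ over the shell $v(\beta)=i$ is $1-p^{-i-1}$. The shells with $i>l$ and $i\equiv r\bmod 2$ together contribute $p(1-p^{-l-1})/(p^2-1)$. So the right side is
$$d_r\Big(\frac{l-r+1}2+\frac{p(1-p^{-r})}{p^2-1}\Big),$$
which is the same number.

*Case 2: $k\ge1$ or $l<r$.* Then $m<r$, and $v(\alpha_j-\beta)=m$ on the support of $N_M$. If $m<0$, both sides vanish. If $m\ge0$, then $\int N_M=1$ and the right side is $1+p+\dots+p^m$. The invariants $a$ are $m$ and $\min(m,r-2)$, and $m=r-1$ forces $l=r-1$. In either case (4.1) gives $1+p+\dots+p^m$ for the left side. ∎

### 5.2 Vertical curves

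For $i\in I$, let $q_i$ and $v_i$ be the residue cardinality and the valuation of $F_i$, and let $\vartheta_i$ generate its inverse different. Put
$$\kappa_i(\alpha_i)=\sum_{0\le m\le v_i(\alpha_i/\vartheta_i)}q_i^m.$$
The spherical vector of $\mathrm{Ind}(|\cdot|_{F_i})$ has $f(\mathsf w\mathsf n(b))=\max(1,|b|_{F_i})^{-2}$. Its Fourier transform is a constant times $\sum_{0\le m\le v_i(\alpha_i/\vartheta_i)}q_i^{-m}$. Hence $\kappa_i$ is a modular function on $F_i^\times$.

**Proposition 5.3.** *Let $C\subset Z$ be a vertical formal curve. There are $i\in I$ and an $x$-stable self-dual $\mathcal O_E$-lattice $\Lambda'\subset\mathbb V_i^\perp$ such that, for regular $(x,u)$ with $u=u_i+u'$,*
$$C\cdot\mathcal Z(u)=\kappa_i(\alpha_i)\,1_{\Lambda'}(u').$$
*Each $(i,\Lambda')$ belongs to only finitely many curves.*

*Proof.* The normalization of $C$ is $\mathrm{Spf}\,\mathbb F[[t]]$, and we view $\mathcal X$ as a $p$-divisible group over $\mathrm{Spec}\,\mathbb F[[t]]$. Its generic fiber is not supersingular. Otherwise $\mathcal X$ would be isogenous to a constant group [OZ], the framing would be a quasi-isogeny over $\mathrm{Spec}\,\mathbb F[[t]]$, and $C$ would lie in $\mathcal M_{\rm red}$.

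Let $\mathbf L$ be the $F$-crystal of (G4) at the geometric generic point. Its Hodge slopes are $(-1,0,\dots,0,1)$. So its part of negative slope has degree $-1$, and is therefore simple of slope $-1/h$ and rank $h$ for some $h$. The break points of the Newton polygon lie on the Hodge polygon. By the Newton–Hodge decomposition [Ka, Theorem 1.6.1],
$$\mathbf L=\mathbf L_{<0}\oplus\mathbf L_0\oplus\mathbf L_{>0}.$$
Here $\mathbf L_{>0}$ is dual to $\mathbf L_{<0}$. Up to a twist, $\mathbf L_{<0}$ is the Dieudonné module of a one-dimensional formal group of height $h$. Its endomorphism ring is the maximal order of a central division algebra $D$ of degree $h$.

Since $C\subset Z$, both $\zeta_J$ and $\zeta_{Jx}$ act on the $F$-crystal over $\mathbb F[[t]]$. Endomorphisms of this crystal are determined by their special fiber, so $F[x,J]$ acts on it up to isogeny. The homomorphism $F[x,J]\to D$ factors through a single factor, which must be a division algebra. By duality, the same factor acts on $\mathbf L_{>0}$.

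If this factor were $E$, we would have $2\mid h$ and $2h\le2$, which is impossible. So it is some $B_i$. With $d=[F_i:F]$, we get $2d\mid h$ and $2h\le4d$. Thus $h=2d$, and the $i$-th summand of $\mathbf L[1/p]$ is exactly $(\mathbf L_{<0}\oplus\mathbf L_{>0})[1/p]$.

The subalgebra $E_i=F_i[J]\subset B_i$ is a field. By the above, $\mathcal O_{E_i}\times\mathcal O_E$ preserves $\mathbf L$. This ring commutes with $J$. By Proposition 4.3, it therefore acts on the isocrystal of $\mathcal X$ over $\mathbb F[[t]]$ and preserves the Dieudonné module at the geometric generic point. The Dieudonné functor over $\mathbb F[[t]]$ is fully faithful [dJ], so the ring acts on $\mathcal X$ by quasi-endomorphisms. These are generically endomorphisms, and hence are endomorphisms by [RZ, Proposition 2.9].

So $C$ lies in the locus described in (U4). It is then the special fiber of one of the copies of $\mathcal U_{2,F_i}\cong\mathrm{Spf}\,\mathcal O_{\breve F_i}[[t]]$. The formula follows from (U4) and the degrees in (U2). Finally, $\Lambda'$ is the set of vectors in $\mathbb V_i^\perp$ that lift on $C$, so it is $x$-stable by Lemma 4.2(1). ∎

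### 5.3 The decomposition of $\mathrm{Int}(x,u)$

**Proposition 5.4.** *There is a modular function $\Psi$ such that, for all regular $(x,u)$,*
$$\mathrm{Int}(x,u)=\Psi(\alpha(u))+\sum_{C\text{ horizontal}}C\cdot\mathcal Z(u).$$

*Proof. First step: finiteness.* The vertex lattice of a point of $Z$ is $x$-stable. By Lemma 3.1 and (U1), $Z_{\rm red}$ is covered by the $G_x$-translates of finitely many projective varieties.

By Lemmas 3.1 and 5.1 and Proposition 5.3, the formal curves form finitely many $G_x$-orbits and have open stabilizers. The stabilizer of a point $y\in Z(\mathbb F)$ is compact, so only finitely many formal curves pass through $y$. They are the closed points of the Jacobson scheme obtained from $\mathrm{Spec}\,\widehat{\mathcal O}_{Z,y}$ by removing the preimage of $\mathcal M_{\rm red}$. This scheme is therefore finite. Consequently, the quotient of $\mathcal O_Z$ by the sections killed by an ideal of definition is supported on a locally finite union of formal curves.

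*Second step: the normal cone.* Put $\mathcal G=\mathrm{gr}_{\mathcal I}\mathcal O_{\mathcal N_J}$. Let $\mathcal G_0\subset\mathcal G$ be the subsheaf of sections killed by an ideal of definition. Fix $u$ and apply (4.3) on a quasi-compact open neighborhood of $Z\cap\mathcal Z(u)$. The functional $\lambda_u=\chi(-\otimes^{\mathbb L}\mathcal O_{\mathcal Z(u)})$ kills sheaves of finite length. By the first step,
$$\lambda_u\big(0^*(\mathcal G/\mathcal G_0)\big)=\sum_Cm_C\;C\cdot\mathcal Z(u),$$
where $m_C$ is the intersection multiplicity of $\mathcal N_J$ and $\mathcal N_{Jx}$ along the formal curve $C$. It is $G_x$-invariant. For horizontal $C$ it equals $1$, by Lemma 5.1.

The sheaf $\mathcal G_0$ has dimension at most $n$. It lives on a vector bundle of rank $n-1$ over a thickening of $Z_{\rm red}$. Let $\Gamma$ be an irreducible cone in this bundle, lying over a projective subvariety $Y_\Gamma\subset Z_{\rm red}$. By Riemann–Roch [Fu, Theorem 18.3], $0^*\mathcal O_\Gamma$ is a rational combination of structure sheaves of subvarieties of $Y_\Gamma$ of dimension at most $\dim\Gamma-n+1$.

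Hence $\phi_\Gamma(u):=\lambda_u(0^*\mathcal O_\Gamma)$ vanishes if $\dim\Gamma<n$. If $\dim\Gamma=n$, it is a spherical Schwartz function by (U3). By dévissage,
$$\lambda_u(0^*\mathcal G_0)=\sum_\Gamma m_\Gamma\,\phi_\Gamma(u),$$
where $\Gamma$ runs over the $n$-dimensional components of the support of $\mathcal G_0$ and $m_\Gamma$ is the generic length. Components that do not meet the chosen neighborhood contribute $0$. So the index set can be taken independent of $u$.

*Third step: modularity.* The components $\Gamma$ form finitely many $G_x$-orbits. Their stabilizers are open by (G1). They are compact, because they permute the finitely many vertex lattices of the points of $Y_\Gamma$. Moreover $m_{g\Gamma}=m_\Gamma$ and $\phi_{g\Gamma}(gu)=\phi_\Gamma(u)$. So each orbit contributes a multiple of $\int_{G_x}\phi_\Gamma(gu)\,dg$, which is modular by Lemma 3.4(1).

By Proposition 5.3, the vertical formal curves contribute
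$$\sum_{i\in I}\kappa_i(\alpha_i)\sum_{\Lambda'}m(i,\Lambda')\,1_{\Lambda'}(u')$$
with $G_x$-invariant coefficients $m(i,\Lambda')$. The inner sum is modular in the variables other than $\alpha_i$, by Lemmas 3.1 and 3.4(1) for $\mathbb V_i^\perp$. The function $\kappa_i$ is modular in $\alpha_i$. A tensor product of invariant vectors is invariant, so each product is modular. ∎

## 6 The Arithmetic Fundamental Lemma

**Theorem 6.1.** *Let $(x,u)$ be a regular pair on an odd hermitian space of rank $n\ge1$, and let $(x',u')$ be a matching pair over $F\times F$. Then*
$$\partial\mathrm{Orb}(x',u')=\mathrm{Int}(x,u)\log p.$$

*Proof.* We use induction on $n$, for all choices of the component $\mathcal M$ at once.

Let $n=1$. Then $x=\pm1$, $\omega=1$ and $\mathcal M=\mathcal N_J=\mathcal N_{Jx}=\mathrm{Spf}\,\breve{\mathcal O}$. The valuation $l=v(Q(u))$ is odd. If $l<0$, both sides vanish. Otherwise $\mathrm{Orb}(x',u',s)=\sum_{i=0}^l(-p^{-s})^i$ has derivative $\frac{l+1}2\log p$, while $\mathcal Z(u)$ has length $\frac{l+1}2$ by [Gr].

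Let $n\ge2$. Both sides are locally constant in $x_0$, by Section 2.1 and Proposition 4.4(3). So we may assume that $x$ is separable. Let $u$ vary and define
$$\Delta(\alpha)=\frac{\partial\mathrm{Orb}(\alpha)}{\log p}-\mathrm{Int}(x,u_\alpha)$$
if $\alpha\in A^\times$ is represented by $(\mathbb V,x)$, and $\Delta(\alpha)=0$ otherwise.

By Propositions 3.6, 5.2 and 5.4, we have $\Delta=\Phi-\Psi$ on the represented $\alpha$. These $\alpha$ are singled out by prescribing the signs $\eta(\alpha_j)$ for $j\in\Sigma$. So $\Delta$ is modular by Lemma 3.3(2).

Both terms of $\Delta$ vanish if $Q(u_\alpha)=\mathrm{tr}\,\alpha$ or $(xu_\alpha,u_\alpha)$ is not integral. If $Q(u_\alpha)$ is a unit and $(xu_\alpha,u_\alpha)$ is integral, then $\Delta(\alpha)=0$ by Propositions 2.7 and 4.4(2) and the induction hypothesis. Thus $\Delta$ is supported on $\{\mathrm{tr}\,\alpha\in p\mathcal O\}$, and Lemma 3.3(1) gives $\Delta=0$. ∎

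*Proof of Theorem 1.3.* By Theorem 2.4, $\mathrm{Orb}(x_\gamma,e,0)=0$. Lemma 2.5(2), Theorem 6.1 and Proposition 4.4(1) now give
$$\Omega(\gamma)\,\partial\mathrm{Orb}(\gamma)=-\partial\mathrm{Orb}(x_\gamma,e)=-\mathrm{Int}(x_g,e)\log p=-\mathrm{Int}(g)\log p.\qquad∎$$
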